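\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\F{\mathbb{F}}
\def\V{\mathbb{V}}
\def\proj{\mathbb{P}}
\def\Prob{\mathop{\rm Prob}}
\def\E{\mathop{\bf E}\nolimits}
\def\Var{\mathop{\rm Var}\nolimits}
\def\vol{\mathop{\rm vol}\nolimits}
\def\gap{\mathop{\rm gap}\nolimits}
\def\dist{\mathsf{dist}}
\def\diag{\mathsf{diag}}
\def\tk{\tilde{\kappa}}
\def\bD{{\mathbf D}}
\def\DD{{\mathcal D}}
\def\BB{{\mathcal B}}
\def\VV{{\mathcal V}}
\def\LL{{\mathcal L}}
\def\II{{\mathcal I}}
\def\sA{{\mathscr A}}
\def\sC{{\mathscr C}}
\def\Hd{{\mathcal H}_{\mathbf d}}
\def\sP{\#\mathrm{P}}
\def\BPP{\mathrm{BPP}}
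\begin{document}

\title{{\bf The Complexity of Zero Counting:\\
$\sP$-Hardness for Random Systems and Limits of Smoothed Analysis}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{quote}
{\small
{\bf Abstract.} We prove that counting the real zeros of a Gaussian
random polynomial system is $\sP$-hard. More precisely, for $n$
equations of degrees between $2$ and a fixed bound, a randomized
polynomial time algorithm that finds the number of real zeros with
probability bounded away from zero exists if and only if
$\mathrm{P}^{\sP}=\BPP$. Barring this collapse, no algorithm for zero
counting has polynomial average or smoothed bit complexity.
}\end{quote}

\section{Introduction}

This paper takes up the problem studied by Cucker, Krick, Malajovich
and Wschebor in~\cite{CKMW1,CKMW2,CKMW3}. One is given a system $f$ of
$n$ real forms in $n+1$ variables and asks for the number $Z(f)$ of its
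zeros in real projective space. The cost of the algorithm
in~\cite{CKMW1} is governed by a condition number. In~\cite{CKMW2} a
version $\tk(f)$ of this number is expressed through the distance from
$f$ to the ill-posed systems, and it is then estimated for random and
for randomly perturbed data. The complexity bounds so obtained are
exponential in $n$. So are those of the algorithms for homology that
grew out of this work~\cite{CKS,BCL}.

In the worst case this is to be expected, since zero counting is
complete for a counting class over the reals~\cite{BC}. Worst-case
hardness, however, says nothing about random data. One complex zero of
a random system can be approximated in average polynomial
time~\cite{BP,Lairez}. One real zero can be approximated in polynomial
time, with high probability, when the number of equations is slightly
smaller than $n$~\cite{MS}. It is therefore natural to ask whether a
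better algorithm, or a better probabilistic analysis, would make
counting polynomial as well. We know of no earlier lower bound for this
question. We answer it by a reduction from the worst case of $\sP$ to
the average case of zero counting.

\subsection{Hardness for Random Systems}

Fix an integer $\bD\geq 2$ and, for each $n$, a list of degrees
${\mathbf d}=(d_1,\ldots,d_n)$ with $2\leq d_i\leq\bD$, computable in
time polynomial in $n$. For instance, all the equations may be
quadratic. We write $\Hd$ for the space of systems with these degrees
and $\DD=d_1\cdots d_n$. A {\em random system} is a standard Gaussian
vector of $\Hd$ for the Bombieri-Weyl norm. This is the
Kostlan-Shub-Smale model, for which $\E Z(f)=\sqrt{\DD}$~\cite{Bez2}.

Algorithms are randomized Turing machines that read the binary digits
of the coefficients, as many as their running time allows. This covers
floating-point algorithms working with polynomially many digits. It
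also covers symbolic algorithms for rational data, since truncating the
coefficients after $n^2$ binary places changes $Z(f)$ only with
exponentially small probability (see~\eqref{eq:dist} below).

\begin{theorem}\label{th:main}
Let $\epsilon=1/(10\bD+5)$. For random $f\in\Hd$ the following
statements are equivalent.
\begin{enumerate}
\item[\rm(i)] There are $\alpha>0$ and a polynomial time algorithm
which, for all large $n$, returns with probability at least $\alpha$ a
number within $\sqrt{\DD}\exp(-n^{1-\epsilon})$ of $Z(f)$.
\item[\rm(ii)] There is a polynomial time algorithm which, for all
large $n$, returns $Z(f)$ with probability at least $1-2^{-n}$.
\item[\rm(iii)] $\mathrm{P}^{\sP}=\BPP$.
\end{enumerate}
\end{theorem}

Thus an efficient algorithm that counts the real zeros of one percent
of the quadratic systems, and answers arbitrarily on the others, would
yield an efficient algorithm for every permanent.

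\begin{remark}
Some precision has to be required in (i). Wschebor~\cite{Wschebor} for
equal degrees $d\geq3$, and Subag~\cite{Subag} in general, proved that
$Z(f)/\sqrt{\DD}$ tends to $1$ in probability.

The theorem concerns bit complexity and bounded degrees. It excludes
polynomial time but does not give a lower bound of the form
$\DD^{\Omega(1)}$, because our reduction increases the number of
variables polynomially.
\end{remark}

\subsection{Average and Smoothed Analysis}

Let $\proj(\Hd)$ be the projective space of $\Hd$, with the sine of the
angle as its distance. As in~\cite{CKMW2}, we give the ball
$B(f,\sigma)$ of this space the uniform probability measure. A point of
$\proj(\Hd)$ is handed to an algorithm as one of its two
representatives of norm one, chosen at random.

\begin{corollary}\label{cor:smoothed}
Assume that $\mathrm{P}^{\sP}\neq\BPP$. Let $T(g)$ be the running time
of an algorithm that returns $Z(g)$ for almost all systems $g$ of norm
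one. Then, for every $C>0$ and every choice of radii
$\sigma=\sigma(n)\in(0,1]$,
$$
  \limsup_{n\to\infty}\ \sup_{f\in\proj(\Hd)}\
  \Prob_{g\in B(f,\sigma)}\{T(g)>n^C\}=1 .
$$
For $\sigma=1$ this reads
$$
  \limsup_{n\to\infty}\ \Prob_{g\in \proj(\Hd)}\{T(g)>n^C\}=1 .
$$
\end{corollary}

In particular, polynomial time cannot be reached by discarding a small
set of ill-conditioned inputs, as is done in the weak analysis of
Amelunxen and Lotz~\cite{AL}. Since $Z(f)$ is the zeroth Betti number
of the zero set, the same holds for the computation of homology.

\subsection{Random Self-reduction}

Reductions from the worst case to the average case are known for the
permanent~\cite{Lipton,CPS,AA}, for the Sherrington-Kirkpatrick
partition function~\cite{GK} and for clique counts~\cite{BBB}. They all
express the quantity to be computed through polynomials of low degree.
The function $Z$ has no such expression: it is integer valued, and
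locally constant away from the ill-posed systems.

We show that its jumps nevertheless average out along certain lines.
Add to a few equations of $f$, all of degree $d$, a perturbation $h/s$,
where $h$ encodes a Boolean problem in a few random linear forms. For
$s$ somewhat larger than $n^{d/2}$ the new system is statistically
close to a random one. As $s\to0$ the equations $h=0$ are enforced. Up
to a very small error, the covariance of the zero counts along this
line is holomorphic in $s$, in a sector whose opening exceeds $d\pi/2$.
This opening is what is needed to continue the count analytically from
the first regime to the second.

Several ingredients come from earlier work. Lemma~\ref{lem:near}
extends, from pairs of points to pairs of tangent spaces, second moment
estimates of~\cite{Wschebor,Subag}. Proposition~\ref{prop:list} is a
numerical version of Sudan's list decoder~\cite{Sudan}, and we select
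from the list by one known value, as in~\cite{STV}. Numerical decoders
for a minority of wrong values appear in~\cite{BFLL,Quek}. The Boolean
problem we start from is that of~\cite{EK}, and the quadratic penalty
used to encode it is Rosenberg's~\cite{Rosenberg}.

\section{Setting and Notations}\label{sec:notations}

The Bombieri-Weyl norm $\|\ \|_W$ of a form is the Euclidean norm of
the corresponding symmetric tensor. It is therefore submultiplicative.
A random form of degree $d$ can be written
$x\mapsto\langle G,x^{\otimes d}\rangle$, with $G$ a tensor of
independent standard Gaussians. Linear functionals of its restriction
to a subspace $E$ are represented by tensors in $E^{\otimes d}$. This
gives the following fact.
\begin{quote}
($*$) If $|\langle u,u'\rangle|\leq\varepsilon$ for all unit vectors
$u\in E$, $u'\in E'$, then linear functionals of the restrictions of a
random form of degree $d$ to $E$ and to $E'$ have correlation at most
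$\varepsilon^d$ in absolute value.
\end{quote}

Let $\Sigma_\R\subset\Hd$ be the set of systems with a multiple real
zero, let $N=\dim\proj(\Hd)$, and let
$$
 \tk(f)=\max_{x\in S^n}\frac{\|f\|_W}
 {\big(\sigma_{\min}\big(\diag(d_i^{-1/2})Df(x)_{|T_xS^n}\big)^2
 +|f(x)|^2\big)^{1/2}} .
$$
Here and below $|\ |$ is the Euclidean norm. We will use three known
results.

\begin{theorem}[\cite{CKMW2}]\label{th:CKMW}
One has $\tk(f)=\|f\|_W/\dist(f,\Sigma_\R)$. For random $f$ and
$t\geq N(4n\DD^2+1)$, one has
$\Prob\{\tk(f)\geq t\}\leq13n^2\bD\DD N/t$.
\end{theorem}

It follows that, for large $n$,
\begin{equation}\label{eq:dist}
 \Prob\big\{\dist(f,\Sigma_\R)>2^{-n^2/2}\ \mbox{ and }\
 \|f\|_W\leq2^n\big\}\geq1-2^{-2n}.
\end{equation}

\begin{theorem}[{\cite[Theorems 1 and 2]{Subag}}]\label{th:Subag}
Let $Y\subset S^n$ be the zero set of $p\leq n$ independent random
forms whose degrees are at least $2$ and have product $\BB$. Then
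$\E\vol Y=\vol(S^{n-p})\sqrt{\BB}$ and
$\Var(\vol Y/\E\vol Y)=O(n^{-1/2})$, uniformly in $p$ and in the
degrees.
\end{theorem}

\begin{theorem}[\cite{CPS}]\label{th:CPS}
If a randomized polynomial time algorithm computes the permanent of
every matrix of nonnegative integers with probability bounded away from
zero, then $\mathrm{P}^{\sP}=\BPP$.
\end{theorem}

(The result in~\cite{CPS} is stronger. An inverse polynomial success
probability on random matrices modulo a large enough prime suffices.)

We also need Rice's formula. Let $F$ be a Gaussian vector in a finite
dimensional space of smooth maps from a Riemannian manifold
${\mathcal M}$ to a Euclidean space. Assume that each $F(x)$ has a
density $p_x$, and let $\Gamma$ be a submanifold of the target. Then
$F$ is almost surely transversal to $\Gamma$ and, for every Borel
function $\psi\geq0$,
\begin{equation}\label{eq:rice}
 \E\int_{F^{-1}(\Gamma)}\psi(x,F)\,dx=\int_{\mathcal M}\int_\Gamma
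 p_x(v)\,\E\big[\psi(x,F)\,J(\pi_vDF(x))\mid F(x)=v\big]\,dv\,dx .
\end{equation}
Here $\pi_v$ is the projection onto the normal space of $\Gamma$ at
$v$, and $J(M)=\det(MM^{\rm t})^{1/2}$. This is the coarea formula on
the manifold $\{(F,x)\mid F(x)\in\Gamma\}$; see~\cite[Ch.~6]{AW}
and~\cite{Stecconi}.

For a polynomial $P$ we write $\|P\|_1$ for the sum of the absolute
values of its coefficients. Suppose that $P$ is univariate of degree at
most $j$, and that $|P|\leq\varepsilon$ at $j+1$ points of $[0,1]$ with
mutual distances at least $\tau$. Lagrange's formula gives
\begin{equation}\label{eq:lagrange}
  \|P\|_1\leq(j+1)(2/\tau)^j\varepsilon .
\end{equation}

\medskip\noindent{\bf Parameters.}\quad
The reduction depends on an integer $m$, always assumed large in terms
of $\bD$. Asymptotic notation refers to $m\to\infty$, and implied
constants depend only on $\bD$. We set
$$
 n=m^{50(2\bD+1)},\quad p=n-m,\quad k=m^3,\quad \delta=m^{-5},\quad
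 \eta=e^{-n\delta^2/100},
$$
$$
 K=n/m^{19},\quad K_0=K/m^3,\quad \lambda=e^{-m^8},\quad
 U=\lambda^{-K_0}=e^{m^5K}.
$$
Note that $\log n=O(\log m)$, $\lambda^K=U^{-m^3}$ and
$\eta\leq\lambda^{2K}$.

After reordering the equations we may assume that $d_1=\cdots=d_m=d$.
We split a random system as $f=(w,g)$, where $w$ consists of the first
$m$ forms. We let
$$
 Y=\{x\in S^n\mid g(x)=0\},\qquad \BB=d_{m+1}\cdots d_n,\qquad
 \VV=\E\vol Y=\vol(S^m)\sqrt{\BB}.
$$
Almost surely $Y$ is a manifold of dimension $m$. Let
$\ell=(z_1,\ldots,z_m,y_1,\ldots,y_k)$ be independent random linear
forms, independent of $f$, and let
$$
  \Phi=(z,y,w):S^n\to\V:=\R^m\times\R^k\times\R^m .
$$
We use the letters $z,y,w$ also for the coordinates of $\V$, and we put
$r=|y|/\sqrt k$. For $\Gamma\subset\V$ we define the normalized count
$$
  X(\Gamma)=\VV^{-1}\,\#\{x\in Y\mid\Phi(x)\in\Gamma\}.
$$

\medskip\noindent{\bf The deformation.}\quad
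Let $\bar d\in\{0,1\}$ be the parity of $d$, and let $\Lambda$ be the
set of real roots of $t^d-t^{\bar d}$. Thus $\Lambda=\{\pm1\}$ for even
$d$ and $\Lambda=\{0,\pm1\}$ for odd $d$. A {\em constraint} is a
polynomial $\Pi\in\Z[z_1,\ldots,z_{m-1}]$ which is the sum of a
quadratic form and a constant, is nonnegative on $\Lambda^{m-1}$, and
satisfies $\|\Pi\|_1\leq50m^3$. All our estimates are uniform in $\Pi$.
To a constraint we attach the map $H:\R^m\to\R^m$ given by
$$
 H_i(z)=z_i^d-z_i^{\bar d}\quad(i<m),\qquad
 H_m(z)=z_m^d-(1-2\Pi(z))\,z_m^{\bar d}.
$$
Its real zeros are nondegenerate, and they form the set
$$
 {\mathcal Z}_\Pi=\{\zeta\in\Lambda^m\mid\zeta_m=0\ \mbox{ or }\
 \Pi(\zeta)=0\}.
$$
All monomials of $H$ have degree at most $d$ and of the parity of $d$.
Hence
$$
  h(z,y)=r^dH(z/r)
$$
is a system of $m$ forms of degree $d$, and
$\sum_i\|h_i\|_1=O(m^3)$. For $s>0$ and $\zeta\in\R^m$ we set
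$$
 \Gamma_s=\{h(z,y)+sw=0\},\qquad
 \Gamma^\zeta=\{z=r\zeta,\ y\neq0\},\qquad
 \Gamma_0=\bigcup_{\zeta\in{\mathcal Z}_\Pi}\Gamma^\zeta .
$$
For every $s\geq0$ the map $h+sw$ is a submersion along $\Gamma_s$. The
real zero set of $h$ in $\V$ is $\Gamma_0\cup\{z=0,\,y=0\}$, and
$\Phi(Y)$ almost surely avoids the second set, whose codimension
exceeds $m$. So, for each $s\geq0$, the system $(h(\ell)+sw,g)$ almost
surely has no multiple real zero.

We abbreviate $X_s=X(\Gamma_s)$ and $\omega(\zeta)=X(\Gamma^\zeta)$.
Then
\begin{equation}\label{eq:Xs}
 X_s=\frac2\VV\,Z\big(w+h(\ell)/s,\ g\big)\quad(s>0),\qquad
 X_0=\sum_{\zeta\in{\mathcal Z}_\Pi}\omega(\zeta).
\end{equation}
The weights $\omega(\zeta)$ depend on $g$ and $\ell$, but neither on
$w$ nor on $\Pi$. Finally, we parametrize the deformation by
$$
 s(v)=m^6n^{d/2}\left(\frac{1-v}{1+v}\right)^{(2d+1)/4},\qquad |v|<1 .
$$

\section{The proofs}\label{sec:proofs}

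\subsection{The main results}

We derive Theorem~\ref{th:main} from three propositions, which are
proved in the following subsections. The first says that the weights
are nearly equal.

\begin{proposition}\label{prop:weights}
There is a number $I\geq5^{-m}$ such that $\E\omega(\zeta)=I$ and
$\Var\omega(\zeta)=o(I^2)$, uniformly for $\zeta\in\{\pm1\}^m$.
\end{proposition}

The second is the central step. It says that $X_0$ is determined by the
counts for very large values of $s$.

\begin{proposition}\label{prop:extra}
Let $P$ be the polynomial of degree at most $K$ that agrees with
$t\mapsto X_{s(\lambda t)}$ at $t=0,\frac1K,\ldots,1$. There is a
linear form $\LL$ on polynomials of degree at most $K$, with
coefficients bounded by $2^{m^2}U$ and computable to $n$ binary places
in polynomial time, such that each of the following holds with
probability at least $1-e^{-m}$.
\begin{enumerate}
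\item[\rm(a)] $\|P\|_1\leq U$.
\item[\rm(b)] $|X_{s(\lambda t)}-P(t)|\leq U^{-m^3/2}$, for any
$t\in[0,1]$ fixed in advance.
\item[\rm(c)] $|X_0-\LL P|\leq e^{-2m^2}$.
\end{enumerate}
\end{proposition}

The third recovers $P$ from values most of which may be wrong. Let
$q=8m^2$ and $R=q^2K$.

\begin{proposition}\label{prop:list}
Let $t_1,\ldots,t_R\in[0,1]$ be rationals with mutual distances at
least $R^{-3}$, and let $b_1,\ldots,b_R$ be rationals. In polynomial
time one can compute a list of $R^{O(1)}$ polynomials of degree at most
$K$ with the following property. If $P\in\R[t]$ has degree at most $K$,
$\|P\|_1\leq U$, and $|P(t_i)-b_i|\leq U^{-10q}$ for more than $2qK$
indices $i$, then $\|\tilde P-P\|_1\leq U^{-3}$ for some $\tilde P$ in
the list.
\end{proposition}

Let $\sA$ be a polynomial time algorithm. We call an answer of $\sA$
{\em accurate} if it meets the tolerance in Theorem~\ref{th:main}(i).

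\begin{lemma}\label{lem:self}
There is a polynomial time procedure which, given a constraint $\Pi$,
the random pair $(f,\ell)$ and the answer of one run of $\sA$ on $f$,
returns a number $\tilde X$ such that
$$
 \Prob\big\{\mbox{the given answer is accurate and }
 |\tilde X-X_0|>e^{-m^2}\big\}=O(m^{-2}).
$$
\end{lemma}

\begin{proof}
The procedure draws $t_0,\ldots,t_R$ independently and uniformly from
$2^{-n}\Z\cap[0,1)$, and forms
$$
 w^\circ=w-\frac{h(\ell)}{s(\lambda t_0)},\qquad
 f^{(i)}=\Big(w^\circ+\frac{h(\ell)}{s(\lambda t_i)},\ g\Big)
 \quad(0\leq i\leq R).
$$
Note that $f^{(0)}=f$. It runs $\sA$ on $f^{(1)},\ldots,f^{(R)}$. For
$0\leq i\leq R$, let $b_i$ be $2/\VV$ times the answer for $f^{(i)}$,
computed to $n$ binary places. The procedure applies
Proposition~\ref{prop:list} to the data with $i\geq1$. It selects from
the list a polynomial $\tilde P$ minimizing $|\tilde P(t_0)-b_0|$, and
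returns $\tilde X=\LL\tilde P$.

Given $\ell$ and the $t_i$, each coefficient of $f^{(i)}$ is Gaussian
with variance at least $1$. Computing with polynomially many digits
therefore produces all the digits that $\sA$ reads, except with
probability $2^{-n}$. So we may analyze the procedure with exact
Gaussian variables.

Outside an event of probability $e^{-\Omega(n)}$ all the forms in
$\ell$ have norm at most $2\sqrt n$. In that case
$\|h(\ell)\|_W=O(m^3n^{d/2})$, and $w^\circ$ is a translate of $w$ by a
vector of norm $O(m^{-3})$ that depends only on $\ell$ and $t_0$. At a
cost of $O(m^{-3})$ in total variation we may thus assume that
$w^\circ$ is standard Gaussian and independent of
$g,\ell,t_0,\ldots,t_R$. We apply Proposition~\ref{prop:extra} with
$w^\circ$ in place of $w$, which does not affect $X_0$. With
probability at least $1-(R+3)e^{-m}$, statements (a) and (c) hold and
(b) holds at every $t_i$. We have $\sqrt\DD/\VV=m^{O(m)}$,
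$n^{1-\epsilon}=n/m^{10}$ and $U^{10q}=\exp(80n/m^{12})$.
By~\eqref{eq:Xs}, every accurate answer then gives
$$
  |P(t_i)-b_i|\leq U^{-10q}.
$$

Condition on $(w^\circ,g,\ell)$. The $R+1$ pairs formed by $t_i$ and
the answer for $f^{(i)}$ are independent and identically distributed.
Let $a$ be the conditional probability that an answer is accurate. The
event that $a<m^{-2}$ and the answer for $f^{(0)}$ is accurate has
probability at most $m^{-2}$. If $a\geq m^{-2}$, the expected number of
accurate answers with $i\geq1$ is at least $8qK$. By Chebyshev's
inequality there are then more than $2qK$ of them with probability
$1-O(1/K)$. The $t_i$ are $R^{-3}$-separated with probability
$1-O(1/R)$. Outside these exceptional events the list has a member
within $U^{-3}$ of $P$. Hence, if the answer for $f^{(0)}$ is accurate,
the selected polynomial satisfies
\begin{equation}\label{eq:anchor}
  |\tilde P(t_0)-P(t_0)|\leq3U^{-3}.
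\end{equation}

Both $P$ and the list are independent of $t_0$. A member with
$\|\tilde P-P\|_1>U^{-2}$ satisfies~\eqref{eq:anchor} for a fraction at
most $e^{-m}$ of the possible values of $t_0$. Indeed, otherwise $K+1$
of these values would have mutual distances at least $e^{-m}/(2K)$,
and~\eqref{eq:lagrange} would give
$\|\tilde P-P\|_1\leq3(K+1)(4Ke^m)^KU^{-3}<U^{-2}$. Thus, outside a
further event of probability $R^{O(1)}e^{-m}$, the selected polynomial
is within $U^{-2}$ of $P$. Then
$|\LL\tilde P-X_0|\leq2^{m^2}U^{-1}+e^{-2m^2}$, which proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
It is clear that (ii) implies (i).

\smallskip
{\em (i) implies (iii).} For $c\in\F_2[t_1,\ldots,t_l]$ of degree at
most $3$, let $\gap(c)=\sum_{t\in\F_2^l}(-1)^{c(t)}$. Every $\sP$
function reduces to a single evaluation of $\gap$~\cite{EK}. Indeed,
the satisfying assignments of a circuit correspond bijectively to the
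solutions of a quadratic system $c_1=\cdots=c_j=0$ over $\F_2$, and
their number is $2^{-j}\gap(\sum_iu_ic_i)$, where the $u_i$ are new
variables. We may make $l$ large by adding unused variables. By
Theorem~\ref{th:CPS} it is enough to compute $\gap(c)$, for every $c$,
with probability at least $\alpha-o(1)$.

Let $m-1$ be the number of subsets $S\subset\{1,\ldots,3l\}$ with
$|S|\leq3$, and index $z_1,\ldots,z_{m-1}$ by these subsets. For
$b\in\{0,1\}^{3l}$ put $b_S=\prod_{i\in S}b_i$. Define
$\zeta(b)\in\{\pm1\}^{m-1}$ by $\zeta(b)_\emptyset=1$ and
$\zeta(b)_S=1-2b_S$ for $S\neq\emptyset$. Draw a uniformly random
affine map $a:\F_2^{3l}\to\F_2^l$, and expand
$$
  c(a(b))\equiv\sum_{S\in{\mathcal S}}b_S\pmod 2 ,
$$
where ${\mathcal S}$ is a family of sets of size at most $3$.

Let $\beta_\emptyset=z_\emptyset$, and
$\beta_S=(z_\emptyset-z_S)/2$ for $S\neq\emptyset$. Write each $S$ with
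$|S|\geq2$ as a disjoint union of nonempty sets $S'$ and $S''$. For
$0\leq j<m$ let
\begin{align*}
 \Pi_j={}&4\Big(\sum_{S\in{\mathcal S}}\beta_S-j\beta_\emptyset\Big)^2
 +4\sum_{|S|\geq2}\big(\beta_{S'}\beta_{S''}-2\beta_S\beta_{S'}
   -2\beta_S\beta_{S''}+3\beta_S^2\big)\\
 &+21m^2\sum_S(1-z_S^2).
\end{align*}
The first line is an integer quadratic form of $\|\ \|_1$-norm at most
$20m^2$. So $\Pi_j$ is positive at the points of $\Lambda^{m-1}$ that
have a zero coordinate. On $\{\pm1\}^{m-1}$ we may assume
$z_\emptyset=1$, since $\Pi_j$ is even. Then all $\beta_S$ lie in
$\{0,1\}$, and each term of the second sum is nonnegative and vanishes
exactly when $\beta_S=\beta_{S'}\beta_{S''}$. Therefore $\Pi_j$ is a
constraint, and its zeros in $\Lambda^{m-1}$ are the points
$\pm\zeta(b)$ with $\sum_{S\in{\mathcal S}}b_S=j$.

Let $W_j$ be the value of $X_0$ for $\Pi_j$ minus its value for the
constant constraint $1$. Let $\bar\omega(b)$ be the sum of the four
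weights $\omega(\pm\zeta(b),\pm1)$. By~\eqref{eq:Xs}, $W_j$ is the sum
of $\bar\omega(b)$ over the $b$ with $\sum_{S\in{\mathcal S}}b_S=j$.
Hence
$$
 G_0:=\sum_jW_j=\sum_b\bar\omega(b),\qquad
 G_1:=\sum_j(-1)^jW_j=\sum_b\bar\omega(b)(-1)^{c(a(b))}.
$$
The weights do not depend on $a$. The signs $(-1)^{c(a(b))}$ are
pairwise independent, with mean $2^{-l}\gap(c)$. By
Proposition~\ref{prop:weights},
$$
 \E\big(G_1-2^{-l}\gap(c)\,G_0\big)^2\leq\sum_b\E\bar\omega(b)^2
 \leq32\cdot2^{3l}I^2 .
$$
Also, $G_0$ has mean $4\cdot2^{3l}I$ and standard deviation
$o(2^{3l}I)$. So, with probability $1-o(1)$,
$$
  G_0\geq2\cdot2^{3l}I\qquad\mbox{and}\qquad
  \big|2^lG_1/G_0-\gap(c)\big|\leq\tfrac14 .
$$

Now let $\sA$ be the algorithm in (i). Draw $f$ and $\ell$, run $\sA$
once on $f$, and apply Lemma~\ref{lem:self} with these same data to
each of the $m+1$ constraints. With probability at least
$\alpha-O(1/m)$ we obtain $G_0$ and $G_1$ within $2me^{-m^2}$. Since
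$I\geq5^{-m}$, rounding the computed value of $2^lG_1/G_0$ gives
$\gap(c)$ with probability at least $\alpha-o(1)$.

\smallskip
{\em (iii) implies (ii).} Here $n$ is arbitrary. Suppose that the event
in~\eqref{eq:dist} holds, and let $\varepsilon=2^{-n^2/2}$. At a
critical point $x$ of $f:S^n\to\R^n$, Theorem~\ref{th:CKMW} gives
$|f(x)|\geq\|f\|_W/\tk(f)>\varepsilon$. So $f$ is a covering, with
$2Z(f)$ sheets, over the open ball of radius $\varepsilon$ about $0$.
Let $\varphi$ be a probability density supported in
$[-\varepsilon/n,\varepsilon/n]^n$ which is a product of tent
functions. By the area formula,
$$
  2Z(f)=\int_{S^n}\varphi(f(x))\,\big|\det Df(x)_{|T_xS^n}\big|\,dx .
$$
Transfer the integral to the faces of a cube by central projection. The
integrand is Lipschitz in $x$ and in $f$, with constant $2^{n^{O(1)}}$.
The integral is therefore within $1/4$ of a Riemann sum of
$2^{n^{O(1)}}$ nonnegative dyadic numbers, each computable in
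polynomial time from $n^{O(1)}$ digits of $f$. After scaling, this sum
is a $\sP$ function of those digits. Under (iii) it can be computed in
polynomial time with error probability $2^{-2n}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:smoothed}]
If $f$ is random, then $f/\|f\|_W$ is uniform on the unit sphere, and
its first $n^C$ digits can be computed in polynomial time with
probability $1-o(1)$. Suppose that the second assertion fails. Running
the algorithm on $f/\|f\|_W$ for $n^C$ steps then gives statement (i)
of Theorem~\ref{th:main}, a contradiction. The first assertion follows,
because the average over $f$ of the uniform measures on $B(f,\sigma)$
is the uniform measure on $\proj(\Hd)$.
\end{proof}

\subsection{The covariance of two zero counts}

To avoid the singularity of the two-point density on the diagonal we
perturb one copy of $g$ very slightly. Let $\tilde g$ be an independent
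copy of $g$, and let
$$
 g_t=g\cos t+\tilde g\sin t,\qquad \theta=e^{-n^2},\qquad
 g'=g_\theta,\qquad Y'=\{x\in S^n\mid g'(x)=0\}.
$$
We call $(x,x')\in Y\times Y'$ {\em almost orthogonal} if
$|\langle u,u'\rangle|<\delta$ for all unit vectors
$u\in\R x\oplus T_xY$ and $u'\in\R x'\oplus T_{x'}Y'$.

\begin{lemma}\label{lem:near}
Let $V$ and $V'$ be the sets of regular zeros in $S^n$ of two fixed
systems of $m$ forms of degree $d$. The expected number of pairs in
$(Y\cap V)\times(Y'\cap V')$ which are not almost orthogonal is at most
$\eta\VV^2/2$.
\end{lemma}

\begin{proof}
Let $M=\diag(d_i^{-1/2})Dg(x)_{|x^\perp}$, a standard Gaussian
$p\times n$ matrix, and let $J=J(M)$. Define $M'$ and $J'$ in the same
way from $g'$ and $x'$. Let $\chi$ be the indicator that $(x,x')$ is
not almost orthogonal. The determinant of $Dg(x)$ on $T_xV$ is at most
$\sqrt\BB\,J$ in absolute value. By~\eqref{eq:rice}, the expectation in
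the statement is at most
\begin{equation}\label{eq:two}
 \BB\int_{V\times V'}\rho(x,x')\,
 \E\big[JJ'\chi\mid g(x)=g'(x')=0\big]\,dx\,dx' ,
\end{equation}
where $\rho(x,x')$ is the density of $(g(x),g'(x'))$ at $0$. Since all
degrees are at least $2$,
$$
 \rho(x,x')\leq(2\pi)^{-p}
 \big(1-\cos^2\theta\,\langle x,x'\rangle^4\big)^{-p/2}.
$$
As $\BB=m^{O(m)}\VV^2$, it suffices to bound the integral
in~\eqref{eq:two} by $n^{O(m)}e^{-n\delta^2/64}$.

We begin with three estimates. First, $J^2$ is a product of independent
chi-square variables with $m+1,\ldots,n$ degrees of freedom. Hence
\begin{equation}\label{eq:moments}
  \E J^2\leq n^{O(m)}p!,\qquad \E J^4\leq n^{O(m)}p!^2 .
\end{equation}
These bounds persist if we condition on the vanishing of linear
functionals each of which involves a single pair $(g_i,g_i')$. Indeed,
the rows of $M$ then remain independent and centered, their covariances
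decrease, and $J^2$ and $J^4$ are convex in each row. Second, the
duplication formula for the Gamma function gives
\begin{equation}\label{eq:spheres}
 (2\pi)^{-p}\,p!\,\vol(S^p)^2=O(\sqrt n),\qquad\mbox{and also}\qquad
 \vol(S^{n-1})\leq n^{O(m)}\vol(S^p).
\end{equation}
Third, let $W\subset\R^{n+1}$ be a uniformly random subspace of
dimension $m+1$. By B\'ezout's theorem it almost surely meets $V'$ in
at most $2d^m$ points. Crofton's formula gives, for $\varphi\geq0$,
\begin{equation}\label{eq:crofton}
  \int_{V'}\varphi\leq d^m\vol(S^p)\,\E\sup_{W\cap S^n}\varphi .
\end{equation}
In particular $V'$, and likewise $V$, has volume at most
$d^m\vol(S^p)$.

\smallskip
{\em Pairs with $|\langle x,x'\rangle|\geq\delta/2$.} Put
$b=1-\langle x,x'\rangle^2$. The number
$1-\cos^2\theta\,\langle x,x'\rangle^4$ is at least $b(1+\delta^2/4)$
and at least $\sin^2\theta$. Since $(\sin\theta)^{-2/n^2}\leq8$,
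$$
 \rho(x,x')\leq8(2\pi)^{-p}\big(b(1+\delta^2/4)\big)^{-p/2+1/n^2}
 \leq8(2\pi)^{-p}e^{-n\delta^2/64}\,b^{-p/2+1/n^2}.
$$
For fixed $x$, the minimum of $b$ over $x'\in W\cap S^n$ has the Beta
distribution with parameters $p/2$ and $(m+1)/2$. Its density is at
most $n^{O(m)}b^{p/2-1}$. So~\eqref{eq:crofton} gives
$\int_{V'}b^{-p/2+1/n^2}dx'\leq n^{O(m)}\vol(S^p)$. Together
with~\eqref{eq:moments} and~\eqref{eq:spheres}, this proves the
required bound for this part of the integral.

\smallskip
{\em Pairs with $|\langle x,x'\rangle|<\delta/2$.} For unit vectors
$u\perp x$ and $u'\perp x'$ let
$$
 \tau(u,u')=\max\{|\langle u,x'\rangle|,|\langle x,u'\rangle|,
 |\langle u,u'\rangle|\},\qquad
 \Omega=\{(u,u')\mid\delta/4<\tau<\delta\}.
$$
The usual bound for spherical caps gives
$\vol\Omega\leq6e^{-n\delta^2/32}\vol(S^{n-1})^2$.

Let ${\mathcal N}$ be the product of the unit spheres of
$\ker M=T_xY$ and $\ker M'=T_{x'}Y'$. It is connected, and $\tau$
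vanishes somewhere on it. If $\chi=1$, then some pair
$(u,u')\in{\mathcal N}$ makes the $2\times2$ matrix of inner products
between $(x,u)$ and $(x',u')$ have norm at least $\delta$, so that
$\tau(u,u')\geq\delta/2$. Hence $\tau$ takes the value $\delta/2$ on
${\mathcal N}$. Moving each vector by at most $\delta/10$ from such a
point keeps the pair in $\Omega$. Therefore
$$
  \chi\leq m^{O(m)}\vol({\mathcal N}\cap\Omega).
$$

Now apply~\eqref{eq:rice}, under the conditional law, to the map
$(u,u')\mapsto(Mu,M'u')$ on $\Omega$, with weight $JJ'$. The Jacobian
of this map at its zeros is also $JJ'$. So the integrand
in~\eqref{eq:two} is at most
$$
 m^{O(m)}\int_\Omega\rho(x,u,x',u')\,
 \E\big[(JJ')^2\mid g(x)=Mu=g'(x')=M'u'=0\big]\,du\,du' ,
$$
where $\rho(x,u,x',u')$ is the density of $(g(x),Mu,g'(x'),M'u')$ at
$0$. On $\Omega$, the planes spanned by $x,u$ and by $x',u'$ satisfy
($*$) with $\varepsilon=2\delta$. For each equation, the
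cross-covariance of the two standard Gaussian pairs involved thus has
norm at most $4\delta^2$. It follows that
$\rho(x,u,x',u')\leq(2\pi)^{-2p}(1-16\delta^4)^{-p}$.
By~\eqref{eq:moments} and~\eqref{eq:spheres}, this part of the integral
is at most
$$
 n^{O(m)}(2\pi)^{-2p}\,p!^2\,\vol(S^p)^4\,
 e^{32n\delta^4-n\delta^2/32}\leq n^{O(m)}e^{-n\delta^2/64}.\qedhere
$$
\end{proof}

To count the almost orthogonal pairs we reverse the roles: we fix $g$
and $g'$ and use the randomness of $\Phi$. For $x\in Y$ choose an
orthonormal basis of $T_xY$. The {\em jet} of $\Phi$ at $x$ is
$$
  \xi=(v,A)=\big(\Phi(x),D\Phi(x)_{|T_xY}\big)\in\V\times\V^m .
$$
The space of jets has dimension $L=(m+1)(k+2m)=O(m^4)$. The jet is
standard Gaussian for the norm
$$
  |\xi|^2=|v|^2+|A_z|^2+|A_y|^2+|A_w|^2/d .
$$
For $a>0$ let $\gamma_a$ be the probability density proportional to
$e^{-a|\xi|^2/2}$.

If $(x,x')$ is almost orthogonal then, by ($*$), the cross-covariance
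of the two jets has norm at most $\delta$. Their joint density is
therefore
\begin{equation}\label{eq:density}
 p_{x,x'}(\xi,\xi')=c_{x,x'}\,\gamma_1(\xi)\gamma_1(\xi')\,
 e^{-{\mathcal R}_{x,x'}(\xi,\xi')/2},
\end{equation}
where ${\mathcal R}_{x,x'}$ is a quadratic form of norm at most
$2\delta$ and $1\leq c_{x,x'}\leq(1-\delta^2)^{-L/2}$. Since
$L\delta\to0$, we have $c_{x,x'}=1+o(1)$ and
\begin{equation}\label{eq:dominate}
 p_{x,x'}(\xi,\xi')\leq(1+o(1))\,\gamma_{1-2\delta}(\xi)\,
 \gamma_{1-2\delta}(\xi').
\end{equation}

To a submanifold $\Gamma\subset\V$ of codimension $m$ we attach the
measure $\nu_\Gamma$ on jets given by
$$
 \int\varphi\,d\nu_\Gamma=\int_\Gamma\int_{\V^m}\varphi(v,A)\,
 |\det(\pi_vA)|\,dA\,dv .
$$
If $\Gamma$ is the zero set of a submersion $G$, then $\nu_\Gamma$ is
the measure $\boldsymbol{\delta}(G(v))\,|\det(DG(v)A)|\,dv\,dA$, with
$\boldsymbol{\delta}$ the Dirac mass at $0$. In particular, for
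$S\in GL(\V)$ acting on jets by $S\xi=(Sv,SA)$,
\begin{equation}\label{eq:scale}
 \int\varphi\,d\nu_{S\Gamma}
 =|\det S|^{m+1}\int\varphi(S\xi)\,d\nu_\Gamma(\xi).
\end{equation}

We write $\int\cdots\,d\mu$ for the operation of integrating over the
almost orthogonal pairs of $Y\times Y'$, taking the expectation over
$(g,g')$, and dividing by $\VV^2$. By Theorem~\ref{th:Subag} and the
Cauchy-Schwarz inequality, $\mu$ has total mass at most $1+o(1)$. Put
$$
 \sC(\Gamma,\Gamma')=\iiint p_{x,x'}(\xi,\xi')\,
 d\nu_\Gamma(\xi)\,d\nu_{\Gamma'}(\xi')\,d\mu .
$$

\begin{lemma}\label{lem:cov}
Let $s,s'\geq0$, and let $\Gamma$ and $\Gamma'$ be unions of connected
components of $\Gamma_s$ and $\Gamma_{s'}$ respectively. Then
$|\E X(\Gamma)X(\Gamma')-\sC(\Gamma,\Gamma')|\leq\eta$.
\end{lemma}

\begin{proof}
Let $X'(\Gamma')$ be the normalized count on $Y'$ instead of $Y$.
By~\eqref{eq:rice} applied to $(\Phi(x),\Phi(x'))$, the almost
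orthogonal pairs contribute exactly $\sC(\Gamma,\Gamma')$ to
$\E X(\Gamma)X'(\Gamma')$. The other pairs contribute at most $\eta/2$,
by Lemma~\ref{lem:near} applied for fixed $\Phi$.

It remains to compare $X'(\Gamma')$ with $X(\Gamma')$. Let
$F_t=(h(\ell)+s'w,g_t)$. For each $t$, almost surely
$F_t\notin\Sigma_\R$. Hence the set of $t\in\R/2\pi\Z$ with
$F_t\in\Sigma_\R$ almost surely has measure zero. This set is a
projection of the real algebraic set
$$
 \{(\cos t,\sin t,x,u)\in S^1\times S^n\times S^{n-1}\mid
 F_t(x)=0,\ u^{\rm t}DF_t(x)=0\},
$$
which has $e^{O(n)}$ connected components~\cite{Milnor}. So it consists
of at most $e^{O(n)}$ points. Its law is invariant under translation,
so it meets $[0,\theta]$ with probability at most $\theta e^{O(n)}$.

Suppose that it does not meet $[0,\theta]$. Then the zeros of $F_t$
move continuously for $0\leq t\leq\theta$. Their images under $\Phi$
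stay in $\Gamma_{s'}$, because for $s'=0$ a zero with $\ell(x)=0$ would
be multiple. Thus $X'(\Gamma')=X(\Gamma')$. All our counts are almost
surely at most $2\DD/\VV=e^{O(n)}$, so replacing $X'(\Gamma')$ by
$X(\Gamma')$ changes the expectation by at most
$\theta e^{O(n)}\leq\eta/2$.
\end{proof}

We call {\em core} the set of points of $\V$ with $r\geq1/2$ and
$|w|\leq k$, and also the set of jets over these points.

\begin{lemma}\label{lem:area}
For $s\geq0$ and $\frac1{4(d+1)}\leq a\leq1$ we have
$\int\gamma_a\,d\nu_{\Gamma_s}\leq m^{O(m)}$. If moreover $a\geq3/4$,
the complement of the core contributes at most $e^{-k/4}$ to this
integral.
\end{lemma}

\begin{proof}
We have $|\det(\pi_vA)|\leq|A|^m$, so the integration over $A$ gives a
factor at most $m^{O(m)}$. Let $\varphi$ be a product of probability
densities on the coordinate axes of $\V$, each bounded by $1$. We claim
that $\int_{\Gamma_s}\varphi\leq m^{O(m)}$. The volume element of
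$\Gamma_s$ is at most the sum of the Jacobians of its
$\binom{k+2m}{m}$ projections onto coordinate subspaces of codimension
$m$. By B\'ezout's theorem, each fiber of such a projection has at most
$d^m$ regular points. So each projection contributes at most $d^m$,
which proves the claim. The claim applies to Gaussian densities whose
variances are at least $1/4$, and the first assertion follows.

The indicator of the complement of the core is at most
$e^{3k/8-3|y|^2/2}+e^{(|w|^2-k^2)/4}$. We absorb each of these two
terms into the Gaussian density and use the claim again. This bounds
the contribution by
$$
 m^{O(m)}\big(e^{3k/8}2^{-k}+e^{-k^2/4}3^{m/2}\big)\leq e^{-k/4}.
 \qedhere
$$
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:weights}]
By~\eqref{eq:rice}, using the equation $z-r\zeta=0$ for $\Gamma^\zeta$,
$$
 \E\omega(\zeta)=\int\gamma_1\,d\nu_{\Gamma^\zeta}
 =(2\pi)^{-m/2}\,\E\Big[e^{-mr^2/2}\,
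 \big|\det\big(A_z-\zeta\,Dr(y)A_y\big)\big|\Big].
$$
Changing signs of the $z_i$ shows that this number $I$ is the same for
all $\zeta\in\{\pm1\}^m$. The absolute value of a determinant is even
and convex in each column. So, given $y$ and $A_y$, its expectation is
at least $\E|\det A_z|\geq1/2$. Since $\E r^2=1$, Jensen's inequality
gives $I\geq\frac12(2\pi e)^{-m/2}\geq5^{-m}$.

The manifold $\Gamma^\zeta$ is a cone, so~\eqref{eq:scale} gives
$\int\gamma_a\,d\nu_{\Gamma^\zeta}=I$ for all $a>0$. It is also a
component of $\Gamma_0$ for the constraint $\Pi=0$.
Lemma~\ref{lem:cov} and~\eqref{eq:dominate} now give
$\E\omega(\zeta)^2\leq(1+o(1))I^2+\eta=(1+o(1))I^2$.
\end{proof}

\subsection{The extrapolation}

We continue the covariance of the $X_s$ to two complex domains: a wide
sector, and a small disc about $s=0$.

\begin{lemma}\label{lem:sector}
There is a function $F$, holomorphic and bounded by $e^{O(m^4)}$ on the
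unit bidisc, such that $|\E X_{s(v)}X_{s(v')}-F(v,v')|\leq\eta$ for all
$v,v'\in(-1,1)$.
\end{lemma}

\begin{proof}
The idea is to share the scaling between $\ell$ and $w$. Let
$$
  S_u(z,y,w)=(e^uz,\,e^uy,\,e^{-u}w).
$$
Since $h$ is homogeneous of degree $d$, we have
$\Gamma_s=S_u\Gamma_1$ for $s=e^{(d+1)u}$ and $u$ real.
By~\eqref{eq:scale},
$$
 \sC(\Gamma_s,\Gamma_{s'})=\iiint(\det S_u\det S_{u'})^{m+1}\,
 p_{x,x'}(S_u\xi,S_{u'}\xi')\,d\nu_{\Gamma_1}(\xi)\,
 d\nu_{\Gamma_1}(\xi')\,d\mu .
$$
By~\eqref{eq:density} the integrand is an entire function of $(u,u')$.
We bound it when $|{\rm Im}\,u|$ and $|{\rm Im}\,u'|$ are less than
$\phi_0=\frac{\pi(2d+1)}{8(d+1)}$.

Write $u=u_0+i\phi$ and $u'=u_0'+i\phi'$. The coordinates of $S_u\xi$
are those of $S_{u_0}\xi$ multiplied by $e^{\pm i\phi}$. Hence the
complex extension of the quadratic form $|\ |^2$ has at $S_u\xi$ the
real part $\cos(2\phi)|S_{u_0}\xi|^2$. Moreover
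$$
  \cos2\phi\geq\sin\frac{\pi}{4(d+1)}\geq\frac1{2(d+1)}.
$$
The term ${\mathcal R}_{x,x'}$ has modulus at most
$2\delta(|S_{u_0}\xi|^2+|S_{u_0'}\xi'|^2)$. With $a=\frac1{4(d+1)}$,
the modulus of the integrand is thus at most
$$
 2a^{-L}(\det S_{u_0}\det S_{u'_0})^{m+1}\,
 \gamma_a(S_{u_0}\xi)\,\gamma_a(S_{u_0'}\xi').
$$
By~\eqref{eq:scale} and Lemma~\ref{lem:area}, the integral of this
function is $e^{O(m^4)}$, uniformly in $u_0$ and $u_0'$. By the
theorems of Fubini and Morera, our integral is holomorphic on the
product of the two strips.

Finally, $v\mapsto\frac1{d+1}\log s(v)$ maps the unit disc
holomorphically into the strip $|{\rm Im}\,u|<\phi_0$. The statement
follows from Lemma~\ref{lem:cov}.
\end{proof}

\begin{lemma}\label{lem:disc}
Let $s_1=m^{-13}$. There is a function $F$, holomorphic and bounded by
$m^{O(m)}$ on the unit bidisc, such that
$|\E X_{s_1v}X_{s_1v'}-F(v,v')|\leq e^{-k/5}$ for all $v,v'\in[0,1)$.
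\end{lemma}

\begin{proof}
We first claim that there are holomorphic maps
$$
 \psi_\zeta:\{t\in\C^m\mid|t|_\infty<m^{-4}\}\to\C^m\qquad
 (\zeta\in{\mathcal Z}_\Pi),
$$
with $\psi_\zeta(0)=\zeta$ and $|\psi_\zeta-\zeta|_\infty\leq1/4$,
whose values at a real $t$ are exactly the real solutions of $H(z)=t$.

The polynomial $z^d-z^{\bar d}$ has simple roots. Under a small
perturbation they move holomorphically, and under a small real
perturbation they stay real or nonreal. This solves the first $m-1$
equations, with $z_i=\zeta_i+O(m^{-4})$. The last equation becomes
$$
  z_m^d-(c+\varepsilon)z_m^{\bar d}=t_m,\qquad
  c=1-2\Pi(\zeta),\qquad \varepsilon=O(1/m).
$$
If $c=1$ the same argument applies. Otherwise $c\leq-1$. For even $d$
there is then no real solution. For odd $d$ the left side is
increasing, so there is exactly one. It is the fixed point of the
contraction $z\mapsto(z^d-t_m)/(c+\varepsilon)$ of the disc
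$|z|\leq1/4$, and so it depends holomorphically on $t$. This proves the
claim.

Let $(y,w)$ be as in the core and let $s\in\C$ with $|s|<s_1$. The
vector $t=-sw/r^d$ has norm $O(m^{-10})$, so we may define
$$
  \chi_{\zeta,s}(y,w)=r\big(\psi_\zeta(-sw/r^d)-\zeta\big).
$$
For $0\leq s<s_1$, the part of $\Gamma_s$ in the core is the disjoint
union of the graphs $z=r\zeta+\chi_{\zeta,s}(y,w)$. Consider the map of
jets $T_{\zeta,s}$ that adds $\chi_{\zeta,s}(y,w)$ to $z$ and
$D\chi_{\zeta,s}(y,w)(A_y,A_w)$ to $A_z$. For real $s$ it preserves
Lebesgue measure. By the description of $\nu_\Gamma$ through an
equation, it carries $\nu_{\Gamma^\zeta}$, restricted to the core, to
the measure attached to the corresponding graph. So the part of
$\sC(\Gamma_s,\Gamma_{s'})$ with both jets in the core equals
\begin{equation}\label{eq:core}
 \sum_{\zeta,\zeta'\in{\mathcal Z}_\Pi}\ \int\!\!\iint_{\rm core}
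 p_{x,x'}(T_{\zeta,s}\xi,T_{\zeta',s'}\xi')\,
 d\nu_{\Gamma^\zeta}(\xi)\,d\nu_{\Gamma^{\zeta'}}(\xi')\,d\mu .
\end{equation}

The integrand is holomorphic for $|s|,|s'|<s_1$. Cauchy's estimates
give $\|D\psi_\zeta(t)\|=O(m^{9/2})$ and
$|\psi_\zeta(t)-\zeta|=O(m^{-11/2})$. Also $1/2\leq r\leq|y|$,
$\|Dr\|\leq1$, and
$$
 D\chi_{\zeta,s}=(\psi_\zeta(t)-\zeta)\,Dr
 -D\psi_\zeta(t)\big(s\,r^{1-d}Dw+d\,t\,Dr\big).
$$
Hence $|T_{\zeta,s}\xi-\xi|=O(m^{-11/2})|\xi|\leq\delta|\xi|$. The
quadratic form in the exponent of~\eqref{eq:density}, evaluated at
$(T_{\zeta,s}\xi,T_{\zeta',s'}\xi')$, therefore differs from
$|\xi|^2+|\xi'|^2$ by at most $5\delta(|\xi|^2+|\xi'|^2)$. So the
integrand in~\eqref{eq:core} has modulus at most
$2\gamma_{1-5\delta}(\xi)\gamma_{1-5\delta}(\xi')$. By
Lemma~\ref{lem:area}, \eqref{eq:core} is holomorphic and bounded by
$m^{O(m)}$. We take it as $F(s/s_1,s'/s_1)$.

By~\eqref{eq:dominate} and Lemma~\ref{lem:area}, the remaining part of
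$\sC(\Gamma_s,\Gamma_{s'})$ is at most $m^{O(m)}e^{-k/4}$. We conclude
by Lemma~\ref{lem:cov}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:extra}]
We use the two lemmas through one inequality. Suppose that random
variables $\Xi(v)$ satisfy
$|\E\,\Xi(v)\Xi(v')-F(v,v')|\leq\varepsilon$, where $F$ is holomorphic
and bounded by $C$ on the unit bidisc. Let
$\vartheta(\varphi)=\sum_ic_i\varphi(v_i)$ be a real combination of
point evaluations, and call $\sum_i|c_i|$ its {\em mass}. The Taylor
coefficients of $F$ are bounded by $C$, so
\begin{equation}\label{eq:functional}
 \E\,\vartheta(\Xi)^2\leq C\Big(\sum_{j\geq0}|\vartheta(v^j)|\Big)^2
 +\varepsilon\Big(\sum_i|c_i|\Big)^2 .
\end{equation}

Take first $\Xi(v)=X_{s(v)}$, with $C=e^{O(m^4)}$ and
$\varepsilon=\eta$ as in Lemma~\ref{lem:sector}. For a function
$\varphi$, let $\II\varphi$ be the polynomial of degree at most $K$
that interpolates $t\mapsto\varphi(\lambda t)$ at
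$0,\frac1K,\ldots,1$. Thus $P=\II\,\Xi$. The $\|\ \|_1$-norms of the
Lagrange basis polynomials add up to at most
$\Theta:=(K+1)(2K)^K=U^{o(1)}$.

(a) We have $\E\,\Xi(v)^2\leq e^{O(m^4)}$. Hence
$\E\|P\|_1\leq\Theta e^{O(m^4)}\leq U^{1/2}$, and Markov's inequality
applies.

(b) Let $\vartheta(\varphi)=\varphi(\lambda t)-(\II\varphi)(t)$. Its
mass is at most $2\Theta$. It vanishes on $v^j$ for $j\leq K$, and
$|\vartheta(v^j)|\leq2\Theta\lambda^j$ for $j>K$. Since
$\eta\leq\lambda^{2K}$, inequality~\eqref{eq:functional} gives
$\E\,\vartheta(\Xi)^2\leq U\lambda^{2K}=U^{1-2m^3}$. We conclude by
Markov's inequality.

(c) For $1\leq i\leq m^2$ define $v_i\in(0,1)$ by $s(v_i)=i\,m^{-16}$.
Then
$$
 1-v_i\geq\frac{1-v_i}{1+v_i}
 \geq\big(m^{-22}n^{-d/2}\big)^{4/(2d+1)}\geq m^{-22}n^{-2d/(2d+1)} .
$$
Consequently
\begin{equation}\label{eq:opening}
  K_0(1-v_i)\geq m^{-44}\,n^{1/(2d+1)}\geq m^6 .
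\end{equation}
This is the point where the opening of the sector is used.

Write $[\,\cdot\,]$ for the truncation of a polynomial to its terms of
degree at most $K_0$, and let
$$
  \vartheta_i(\varphi)=\varphi(v_i)-[\II\varphi](v_i/\lambda).
$$
Since $\lambda^{-K_0}=U$, its mass is at most $2\Theta U$. Its value on
$v^j$ is $0$ for $j\leq K_0$, is $v_i^j$ for $K_0<j\leq K$, and is
within $\Theta U\lambda^j$ of $v_i^j$ for $j>K$.
By~\eqref{eq:opening},
$$
 \sum_j|\vartheta_i(v^j)|\leq\frac{v_i^{K_0}}{1-v_i}
 +2\Theta U\lambda^K\leq e^{-m^5}.
$$
So~\eqref{eq:functional} gives
\begin{equation}\label{eq:first}
  \E\big(X_{im^{-16}}-[P](v_i/\lambda)\big)^2\leq e^{-m^5}.
\end{equation}

Next take $\Xi(v)=X_{s_1v}$ as in Lemma~\ref{lem:disc}, and the finite
difference
$$
  \vartheta(\varphi)=\sum_{i=0}^{m^2}(-1)^i\binom{m^2}{i}
  \varphi(i\,m^{-3}).
$$
Its mass is $2^{m^2}$. It vanishes on $v^j$ for $j<m^2$, and
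$|\vartheta(v^j)|\leq2^{m^2}m^{-j}$ for all $j$.
By~\eqref{eq:functional},
\begin{equation}\label{eq:second}
 \E\Big(\sum_{i=0}^{m^2}(-1)^i\binom{m^2}{i}X_{im^{-16}}\Big)^2
 \leq m^{O(m)}(2/m)^{2m^2}+4^{m^2}e^{-m^3/5}\leq e^{-8m^2}.
\end{equation}
We define
$$
  \LL P=\sum_{i=1}^{m^2}(-1)^{i+1}\binom{m^2}{i}\,[P](v_i/\lambda).
$$
Its coefficients are explicit and bounded by $2^{m^2}U$.
By~\eqref{eq:first} and~\eqref{eq:second}, the $L^2$ norm of
$X_0-\LL P$ is at most $e^{-4m^2}+2^{m^2}e^{-m^5/2}\leq e^{-3m^2}$.
Markov's inequality gives (c).
\end{proof}

\subsection{The list decoder}

\begin{proof}[Proof of Proposition~\ref{prop:list}]
We have $R^{O(R)}=\exp(O(m^4K\log m))=U^{o(1)}$. So every factor of
this size is absorbed by one factor $U$.

Since $(qK+1)(q+1)>R$, linear algebra produces a rational polynomial
$Q(t,b)$, of degree at most $qK$ in $t$ and at most $q$ in $b$, with
$\|Q\|_1=1$ and $Q(t_i,b_i)=0$ for all $i$. For $t$ such that
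$Q(t,\cdot)\neq0$, let $\beta_1(t)<\beta_2(t)<\cdots$ be the distinct
real parts of the complex roots of $Q(t,\cdot)$. There are at most $q$
of them. We will show that any $P$ as in the statement stays close to a
single $\beta_j$ on an interval of length $R^{-O(1)}$.

The polynomial $S(t)=Q(t,P(t))$ has degree at most $2qK$. At more than
$2qK$ of the $t_i$ it is bounded by $q(2U)^qU^{-10q}$.
By~\eqref{eq:lagrange}, $\|S\|_1\leq U^{-8q}$.

Some coefficient of $Q$, viewed as a polynomial in $b$, has
$\|\ \|_1$-norm at least $1/(q+1)$. By~\eqref{eq:lagrange}, its maximum
modulus on $[0,1]$ is at least $R^{-O(R)}$. By A.~Markov's inequality
for derivatives of polynomials, its modulus is at least half this
maximum on an interval ${\mathcal T}\subset[0,1]$ of length $R^{-2}$.
Thus $\|Q(t,\cdot)\|_1\geq U^{-1}$ for $t\in{\mathcal T}$.

Let $t\in{\mathcal T}$, and suppose that every root $\varrho$ of
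$Q(t,\cdot)$ is farther than $U^{-4}$ from $P(t)$. Then
$$
 Q(t,b)=S(t)\prod_\varrho\Big(1-\frac{b-P(t)}{\varrho-P(t)}\Big),
$$
and so $\|Q(t,\cdot)\|_1\leq U^{-8q}(1+(1+U)U^4)^q<U^{-1}$. This is a
contradiction. Hence for every $t\in{\mathcal T}$ there is a $j$ with
$|\beta_j(t)-P(t)|\leq U^{-4}$.

Consider a cylindrical algebraic decomposition of $\R^3$, with
coordinates $(t,b,b')$, adapted to the real and imaginary parts of
$Q(t,b+ib')$ and to the two polynomials $b-P(t)\pm U^{-4}$. There is
one with $R^{O(1)}$ cells~\cite[Ch.~5 and~11]{BPR}. It is used only in
the analysis. Over an open interval of the $t$-axis that is a cell and
meets ${\mathcal T}$, the graphs of the $\beta_j$ are cells of the
induced decomposition of the plane. So the signs of
$\beta_j(t)-P(t)\pm U^{-4}$ are constant there. It follows that, for an
absolute integer constant $C$, there are an index $j$ and an interval
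of length $R^{-C}$ on which $|\beta_j-P|\leq U^{-4}$.

The algorithm goes through all $j\leq q$ and all runs of $K+1$
consecutive points of $R^{-C-2}\Z\cap[0,1]$ at which $\beta_j$ is
defined. It computes $\beta_j$ at these points within $U^{-4}$, which
takes polynomial time~\cite[Ch.~10 and~11]{BPR}, and it puts the
interpolating polynomial in the list. One of the runs lies in the
interval found above. For this run, \eqref{eq:lagrange} gives
$$
  \|\tilde P-P\|_1\leq2(K+1)(2R^{C+2})^KU^{-4}\leq U^{-3}.\qedhere
$$
\end{proof}

\end{document}
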